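\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Fuk}{\mathbf{F}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\Ser}{\mathsf{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
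\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[Looijenga Pairs and Lefschetz Fibrations]{Looijenga Pairs, Noncommutative Surfaces, and Lefschetz Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the genus one Lefschetz fibrations over a disc whose total monodromy has rotation number at most one. Apart from one explicit series, they correspond bijectively to deformation types of oriented log Calabi-Yau surfaces with maximal boundary. The same list classifies the smooth proper dg categories of Serre dimension at most two that have a silting object and an elliptic curve as anticanonical divisor: each of them is a Fukaya-Seidel category of exactly one fibration on the list. As applications, we characterize noncommutative quasi del Pezzo surfaces and prove homological mirror symmetry for every rational surface with a smooth anticanonical curve.
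\end{abstract}

\maketitle

\section{Introduction}

The classification of genus one Lefschetz fibrations goes back to Moishezon and Livn\'e \cite{Moi}, who showed that over a sphere the number of singular fibres is a complete invariant. Over a disc this fails, even when the total monodromy is fixed \cite{Aur}. Building on Kuznetsov's theory of pseudolattices \cite{Kuz}, Harder and Thompson \cite{HT} solved the problem for \emph{quasi Landau-Ginzburg models}, which have $n$ singular fibres and total monodromy $\begin{psmallmatrix}1&n-12\\0&1\end{psmallmatrix}$. Their answer matches the classification of \emph{quasi del Pezzo surfaces}, the rational surfaces with a smooth anticanonical curve. The match is one of numerical Grothendieck groups, and they suggested that it should come from an equivalence of categories, under which complex moduli correspond to symplectic structures.

In this paper we extend both sides of this correspondence and prove it for the categories themselves. On the topological side, we replace the condition on the total monodromy by a bound on its \emph{rotation number} $\rho$, which counts how many times it turns the first homology of the fibre. Quasi Landau-Ginzburg models have $\rho=1$. On the algebraic side, we consider \emph{anticanonical categories} (Definition \ref{def:ac}). These are smooth proper dg categories with a functor to the derived category of an elliptic curve that behaves like restriction to an anticanonical divisor. We assume that they have a silting object; this holds for any category with a full exceptional collection and for the derived category of any finite dimensional algebra of finite global dimension. We impose no condition on the Grothendieck group, and in particular no Hodge index theorem.

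Our main results are two classification theorems with the same answer. The first (Theorem \ref{thm:lf}) states that a genus one Lefschetz fibration with $\rho\leq 1$ either is a quasi Landau-Ginzburg model with $n\geq 12$, or comes from a \emph{Looijenga pair}, that is, a rational surface with an anticanonical cycle. Every pair occurs, and the fibration determines the pair up to deformation and corner blow-ups. The ten models of \cite{HT} with $n<12$ correspond to the ten strictly negative semidefinite types; there are infinitely many other types. The second (Theorem \ref{thm:main}) states that the anticanonical categories with a silting object and Serre dimension at most two form disjoint irreducible families, one for each fibration with $\rho\leq1$.

The central point is a Torelli theorem, which recovers the Looijenga pair from the category. To prove it we build the Picard lattice of the pair out of the Grothendieck group, in such a way that interior exceptional curves are represented by exceptional objects. A vanishing theorem shows that distinct classes represented by exceptional objects intersect non-negatively, and this forces any two exceptional collections to describe the same surface.

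We give two applications. Theorem \ref{thm:ncdp} shows that if the powers of the Serre functor grow as they do on a projective surface, then the category is a noncommutative quadric or a blow-up of a noncommutative plane. Theorem \ref{thm:mirror} proves the homological mirror symmetry statement proposed in \cite[Section 5]{HT}, in all degrees and for all complex structures, together with the correspondence between moduli and symplectic forms.

Several earlier results are close to ours. Fibrations with certain parabolic monodromies were classified by Cadavid and V\'elez \cite{CV}, Baykur and Kamada \cite{BK}, and Golla and Lisca \cite{GL}. Orevkov \cite{Ore} gave a procedure that lists representatives of all factorizations of a given $3$-braid; his theorem is the source of our normal form. The passage from a Looijenga pair to a torus fibration is due to Symington \cite{Sym} and is central to \cite{Eng,HK}. We use the theorem of Hacking and Keating \cite{HK}, based on work of Blanc \cite{Bla}, which connects the toric models of a pair. Friedman \cite[Theorem 5.14]{Fri} showed that the smooth topology of a pair determines its deformation type. Our Torelli theorem is a categorical counterpart of his result, and does not use it.

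On the algebraic side, the reconstruction of a category from objects on its anticanonical divisor is an idea of Bondal and Polishchuk \cite{BP} and Seidel \cite{Sei}, which Rains \cite{Rai} has used systematically for noncommutative rational surfaces. Chan and Nyman \cite{CN} used helices on elliptic curves to construct further noncommutative planes. Our vanishing theorem is modelled on results of Kuleshov and Orlov \cite{KO} for del Pezzo surfaces, and Bousseau \cite{Bou} has studied helices on those surfaces by means of their mirror Looijenga pairs. Homological mirror symmetry for del Pezzo surfaces and their noncommutative deformations is due to Auroux, Katzarkov, and Orlov \cite{AKO}, whose symplectic set-up we follow.
\medskip

The paper is organized as follows. Section \ref{sec:cat} introduces factorizations and anticanonical categories and relates the two. Section \ref{sec:pairs} constructs the Looijenga pair and ends with the proofs of the classification theorems. Section \ref{sec:ncdp} treats noncommutative quasi del Pezzo surfaces, and Section \ref{sec:mirror} treats mirror symmetry.

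\section{Factorizations and Anticanonical Categories}\label{sec:cat}

We work over $\bC$. To avoid trivialities, fibrations have at least one singular fibre and categories are nonzero.

\subsection{Generalities on factorizations}

As in \cite{HT}, let $\rE$ be the lattice with basis $a,b$ and skew form $\langle b,a\rangle=1$. A \emph{graded vector} is a primitive vector $v=pa+qb$ together with a \emph{phase} $\phi(v)\in\bR$ such that $-p+iq\in\bR_{>0}e^{i\pi\phi(v)}$. Graded vectors are totally ordered by phase, and $v[1]$ denotes $-v$ with phase $\phi(v)+1$.

Let $\Gamma$ be the preimage of $\mathrm{SL}(2,\bZ)$ in the universal cover of $\mathrm{SL}(2,\bR)$. It acts on the line of phases by increasing maps, and hence on graded vectors. The shift $[1]$ is a central element of $\Gamma$. We write $\tau_v\in\Gamma$ for the lift of the Dehn twist $w\mapsto w-\langle v,w\rangle v$ that fixes the phases of $\pm v$.

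A \emph{frame} is a pair of graded vectors $(w,w')$ with $w<w'<w[1]$ and $\langle w,w'\rangle=1$. The group $\Gamma$ acts simply transitively on frames. For any frame, $\tau_w$ and $\tau_{w'}$ are standard generators of $\Gamma\cong B_3$, and $J=\tau_{w'}\tau_w\tau_{w'}$ takes $(w,w')$ to $(w',w[1])$. Thus $J^2=[1]$. The homomorphism $\deg\colon\Gamma\to\bZ$ with $\deg\tau_v=1$ has $\deg[2]=12$, so an element of $\Gamma$ is determined by its matrix and its degree.

\begin{definition}
A \emph{factorization} is a sequence $v_\bullet=(v_1,\ldots,v_n)$ of primitive vectors, each taken up to sign. Its \emph{total monodromy} is $\beta=\tau_{v_1}\cdots\tau_{v_n}\in\Gamma$, and we put
\[\gamma:=\beta\,[-2].\]
Its \emph{rotation number} is the real number $\rho$ such that $\phi(\beta^m v)=2m\rho+O(1)$.
\end{definition}

A \emph{Hurwitz move} replaces $(v_i,v_{i+1})$ by $(\tau_{v_i}v_{i+1},v_i)$, or is the inverse of such a replacement. Two factorizations are \emph{equivalent} if they differ by Hurwitz moves and the action of $\mathrm{SL}(2,\bZ)$. Equivalence classes of factorizations are the same as isomorphism classes of genus one Lefschetz fibrations over a disc \cite[Theorem 4.1]{HT}.

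\begin{lemma}\label{lem:rho}
We have $\rho\leq1$ if and only if one of the following mutually exclusive conditions holds.
\begin{enumerate}
\item There is a graded vector $u$ with $\gamma u<u$.
\item $n\geq12$ and $\gamma$ is conjugate to $\tau_a^{n-12}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each condition implies $\rho\leq1$, and they are exclusive because twists never decrease phases. Suppose that $\rho\leq 1$ and (1) fails. By continuity $\gamma$ decreases no phase, so it must fix one. There its matrix has a positive eigenvalue. If this were not $1$, then $\gamma$ would decrease the phases on one side of the fixed point. So $\gamma$ is conjugate to $\tau_a^m$ with $m\geq0$, and taking degrees gives $m=n-12$.
\end{proof}

\subsection{Anticanonical categories}

Let $C$ be an elliptic curve. A \emph{stable object} of $\bD(C)$ is a shift of a stable sheaf. Its \emph{graded class} is $(\deg)a+(\operatorname{rank})b$, where sheaves have phase in $(0,1]$. We use the following standard facts \cite{Ati,ST}.
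\begin{itemize}
\item The spherical objects are the stable objects. Those of a given graded class are classified by their determinant, which may be any line bundle of the right degree.
\item Every indecomposable object is an iterated self-extension of a stable object. The self-extensions of a given stable object form a category equivalent to that of finite length $\bC[[x]]$-modules.
\item Autoequivalences act on graded classes through a surjection onto $\Gamma$. The spherical twist $T_V$ acts as $\tau_v$, where $v$ is the class of $V$.
\end{itemize}
We write $\bD^{\geq u}$ and $\bD^{<u}$ for the subcategories of objects whose Harder-Narasimhan factors all have phase $\geq\phi(u)$, respectively $<\phi(u)$. Both are closed under extensions.

By a category we mean a smooth, proper, pretriangulated, idempotent complete dg category. It has a Serre functor $\Ser$, and we put $\omega:=\Ser[-2]$.

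\begin{definition}\label{def:ac}
An \emph{anticanonical category} is a category $\calA$ with a dg functor $F\colon\calA\to\bD(C)$ whose right adjoint $R$ fits into an exact triangle of functors $\omega\to\mathrm{id}\to RF$, the second map being the unit. An \emph{isomorphism} is a pair of equivalences, of sources and of targets, commuting with the functors $F$.
\end{definition}

This is the categorical form of the relative Calabi-Yau condition of \cite{HT}. It gives exact triangles
\begin{equation}\label{eq:tri}
\RHom(B,A)^\vee[-2]\longrightarrow\RHom(A,B)\longrightarrow\RHom(FA,FB).
\end{equation}
In particular, $F$ takes an exceptional object $Q$ to a stable object, whose graded class we also call the graded class of $Q$.

\begin{example}\label{ex:surface}
If $i\colon C\hookrightarrow X$ is a smooth anticanonical curve on a rational surface, then $i^*\colon\bD(X)\to\bD(C)$ is anticanonical, by the Koszul resolution of $\calO_C$.
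\end{example}

\begin{example}\label{ex:directed}
Let $V_1,\ldots,V_n$ be stable objects and let $\mathcal{B}$ be the full dg subcategory on them. The \emph{directed subcategory} $\mathcal{B}^{\to}$ keeps all morphisms from $V_i$ to $V_j$ for $i<j$, the scalars for $i=j$, and nothing for $i>j$. Its category of perfect modules $\calA(V_\bullet)$ has a full exceptional collection and a functor to $\bD(C)$.

This functor is anticanonical (compare \cite{Sei}). Indeed, Serre duality gives a map of bimodules $\mathcal{B}\simeq\mathcal{B}^\vee[-1]\to(\mathcal{B}^{\to})^\vee[-1]$. Its restriction to $\mathcal{B}^{\to}$ vanishes, since the Hochschild homology of $\mathcal{B}^{\to}$ lies in degree zero. The induced map $\mathcal{B}/\mathcal{B}^{\to}\to(\mathcal{B}^{\to})^\vee[-1]$ is a quasi-isomorphism on each pair of objects, so the cone of the unit is $\Ser[-1]$.
\end{example}

\begin{proposition}\label{prop:basic}
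Let $(E_1,\ldots,E_n)$ be a full exceptional collection in an anticanonical category $\calA$. Let $V_i=FE_i$, with class $v_i$.
\begin{enumerate}
\item $\calA$ is isomorphic to $\calA(V_\bullet)$.
\item Mutations of $E_\bullet$ act on $v_\bullet$ by Hurwitz moves.
\item The total monodromy of $v_\bullet$ is independent of $E_\bullet$. If $Q$ is exceptional of graded class $w$, then $\omega Q$ has graded class $\gamma w$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:tri}, $F$ is an isomorphism on $\RHom(A,B)$ whenever $\RHom(B,A)=0$. This gives (1). It also shows that $F$ takes left and right mutation through $E_i$ to $T_{V_i}$ and $T_{V_i}^{-1}$, which gives (2).

For (3), let $T=\Cone(FR\to\mathrm{id})$. Given $V\in\bD(C)$, let $A_j\to RV$ be the component of $RV$ in $\langle E_{j+1},\ldots,E_n\rangle$ and let $W_j=\Cone(FA_j\to V)$. The cone of $A_j\to A_{j-1}$ is
\[\RHom(E_j,\Cone(A_j\to RV))\otimes E_j=\RHom(V_j,W_j)\otimes E_j,\]
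so $W_{j-1}\cong T_{V_j}W_j$. Hence $TV\cong T_{V_1}\cdots T_{V_n}V$, and $\beta$ is determined by $T$. Finally, the composite $F\to FRF\to F$ is the identity, so $TF\cong F\omega[2]$.
\end{proof}

Write $\rG=\mathrm{K}_0(\calA)$, with Euler form $\chi$, and let $f\colon\rG\to\rE$ be induced by $F$. The \emph{period} of $\calA$ is the homomorphism
\[\per\colon\ker f\longrightarrow\Pic^0(C),\qquad [A]\longmapsto\det FA.\]

\begin{lemma}\label{lem:period}
Fix $C$ and the graded classes $v_i$. Two sequences $V_\bullet$, $V'_\bullet$ have the same period if and only if they differ by a translation of $C$ and tensoring with a line bundle of degree zero. For very general $V_\bullet$ the period is injective.
\end{lemma}
\begin{proof}
These autoequivalences change determinants by an arbitrary homomorphism $\rE\to\Pic^0(C)$. The ratios $\det V_i'\otimes(\det V_i)^{-1}$ define a homomorphism $\rG\to\Pic^0(C)$. As $\Pic^0(C)$ is divisible, it factors through $f$ if and only if it vanishes on $\ker f$. For the last claim, $\per(x)$ is a nonconstant function of $V_\bullet$ for each of the countably many $x\neq0$.
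\end{proof}

\subsection{Silting objects and Serre dimension}

A \emph{silting object} is a classical generator $P$ with $\Hom(P,P[j])=0$ for $j>0$. Any full exceptional collection yields one after suitable shifts. For anticanonical categories the converse holds.

\begin{proposition}\label{prop:silting}
An anticanonical category with a silting object has a full exceptional collection.
\end{proposition}
\begin{proof}
Let $P_1,\ldots,P_n$ be the distinct indecomposable summands of a silting object. By \eqref{eq:tri},
\[\Hom(P_i,P_l[j])\cong\Hom(FP_i,FP_l[j])\qquad\text{for }j\leq0.\]
So the $FP_i$ are indecomposable and pairwise non-isomorphic. Group the $P_i$ into blocks according to the stable object of which $FP_i$ is a self-extension, and order the blocks by non-decreasing phase. There are no morphisms of degree $\leq0$ from a later block to an earlier one, hence none at all. Thus the blocks give a semiorthogonal decomposition, and its components are smooth \cite[Theorem 3.24]{LS}.

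We may therefore assume that there is one block. Its endomorphism algebra lies in degree zero and is that of $\bigoplus_i\bC[x]/(x^{l_i})$, for some $l_1<\cdots<l_n$. By smoothness it has finite global dimension, so its Cartan determinant is $\pm1$. This determinant is
\[\det(\min(l_i,l_j))=l_1(l_2-l_1)\cdots(l_n-l_{n-1}),\]
so $l_i=i$. Let $Q_i$ be the cone of the map $P_{i-1}\to P_i$ given by the inclusion of modules, with $P_0=0$. Then $\RHom(P_j,Q_i)$ is zero for $j<i$ and $\bC$ for $j\geq i$. Hence $(Q_n,\ldots,Q_1)$ is a full exceptional collection.
\end{proof}

The \emph{Serre dimension} of $\calA$ is
\[\limsup_{m\to\infty}\frac{-\min\{j:\Hom(G,\Ser^mG[j])\neq0\}}{m},\]
where $G$ is any classical generator. This is the upper Serre dimension of \cite{EL}; for a smooth projective variety it is the usual dimension.

\begin{lemma}\label{lem:dim}
In the setting of Proposition \ref{prop:basic}, $\calA$ has Serre dimension at most two if and only if $\rho\leq1$.
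\end{lemma}
\begin{proof}
Take $G=\bigoplus E_i$ and consider the triangles
\begin{equation}\label{eq:growth}
\RHom(G,\omega^{m+1}G)\to\RHom(G,\omega^mG)\to H_m:=\RHom(FG,T^mFG)[-2m].
\end{equation}
The cohomology of $H_m$ lies in degrees $2m(1-\rho)+O(1)$. It is nonzero: if two of the $v_i$ are independent then any stable object pairs nontrivially with one of them, and otherwise $TV_i\cong V_i$. If $\rho\leq1$, it follows by induction that the complexes $\RHom(G,\omega^mG)$ are uniformly bounded below. If $\rho>1$, one of the first two terms has cohomology in degree $2m(1-\rho)+O(1)$, so the Serre dimension is at least $2\rho$.
\end{proof}

\section{Looijenga Pairs}\label{sec:pairs}

A \emph{Looijenga pair} $(X,D)$ is a smooth projective rational surface with a singular nodal anticanonical curve. We always fix an orientation of the cycle $D$. A \emph{corner blow-up} blows up a node of $D$ and adds the exceptional curve to the boundary. Two pairs are \emph{equivalent} if they are connected by corner blow-ups, their inverses, and deformations, all respecting orientations.

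A \emph{toric model} presents some iterated corner blow-up of $(X,D)$ as the blow-up of a toric pair at smooth points of its boundary. An \emph{interior exceptional curve} is a $(-1)$-curve not contained in $D$, and a pair is \emph{generic} if it has no $(-2)$-curve disjoint from $D$. We take the following facts from \cite{GHK,Fri}. Every pair has a toric model, which may be chosen to contract any given interior exceptional curve. Blowing up very general boundary points of a toric pair gives a generic pair. A pair with the same self-intersection sequence as a toric pair is isomorphic to it.

\subsection{Toric factorizations}

\begin{definition}
A factorization, with chosen gradings, is \emph{toric at $u$} if
\[u[2]>v_1\geq v_2\geq\cdots\geq v_n\geq u.\]
\end{definition}

Given a toric factorization, choose a smooth complete fan in $\rE\otimes\bR$ containing $u$ and the $v_i$, and orient it by phase. For each $i$, blow up a very general point on the toric divisor of $v_i$, with exceptional curve $Z_i$. The result is a generic Looijenga pair with a toric model. Conversely, a toric model gives a toric factorization, unique up to cyclic permutation and the action of $\mathrm{SL}(2,\bZ)$, and hence up to equivalence.

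For $u\leq w\leq u[2]$, let $v_{i+1},\ldots,v_n$ be the vectors smaller than $w$ and put
\[\hat w:=\tau_{v_n}^{-1}\cdots\tau_{v_{i+1}}^{-1}w.\]
Since $\tau_v$ fixes $v$, this \emph{developing map} is an increasing, piecewise linear bijection from $[u,u[2]]$ to $[u,\gamma^{-1}u]$. In particular $\gamma u<u$. The converse rests on the following theorem.

\begin{theorem}\label{thm:orevkov}\textup{\cite[Theorem 1 and Corollary 3]{Ore}}
Let $\beta=WJ^{-p}$, where $p\geq0$ and $W$ is a positive word in the standard generators of $B_3$. Every factorization of $\beta$ is related by Hurwitz moves to one of the following form. Mark some letters of $W$, so that the unmarked letters have product $J^p$, and conjugate each marked letter by the product of the unmarked letters before it. In particular, if $p=0$ then all factorizations of $\beta$ are related by Hurwitz moves.
\end{theorem}

\begin{proposition}\label{prop:normal}
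If $\gamma u<u$, then $v_\bullet$ is related by Hurwitz moves to a factorization that is toric at $u$.
\end{proposition}
\begin{proof}
Choose $u=u_0<u_1<\cdots<u_k=\gamma^{-1}u$ so that consecutive terms are frames, and extend the sequence by $u_{j+k}=\gamma^{-1}u_j$. Then $u_{j-1}+u_{j+1}=c_ju_j$ for some integers $c_j$. After repeatedly inserting sums of neighbours, we may assume that $k\geq4$ and all $c_j\geq0$.

Take the generators of $B_3$ and the element $J$ given by the frame $(u_{-1},u_0)$, and put $\sigma=\tau_{u_0}$. The element $\sigma^{-c}J$ takes this frame to $(u_0,cu_0-u_{-1})$. By induction, $\sigma^{-c_0}J\cdots\sigma^{-c_{j-1}}J$ takes it to $(u_{j-1},u_j)$. For $j=k$ this element is $\gamma^{-1}$, so
\[\beta=(J^{-1}\sigma^{c_{k-1}})\cdots(J^{-1}\sigma^{c_0})J^4.\]
Conjugation by $J$ exchanges the two generators. Moving each $J^{-1}$ to the right therefore gives $\beta=WJ^{4-k}$, where $W$ is a positive word with blocks of lengths $c_{k-1},\ldots,c_0$.

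Apply Theorem \ref{thm:orevkov}, and suppose that $m_j$ letters are marked in the block of length $c_j$. Put
\[g_j=\sigma^{m_0-c_0}J\cdots\sigma^{m_{j-1}-c_{j-1}}J.\]
The condition on the unmarked letters says that $g_k=J^4$. Each marked letter in the $j$th block contributes the conjugate of $\sigma$ by
\[(J^{-1}\sigma^{c_{k-1}-m_{k-1}})\cdots(J^{-1}\sigma^{c_j-m_j})=g_k^{-1}g_j,\]
which is the twist along $g_ju$. As $g_{j+1}u_{-1}=g_ju$, consecutive terms of the sequence $g_ju$ are frames. So this sequence increases from $g_0u=u$ to $g_ku=u[2]$, and the factorization is toric at $u$.
\end{proof}

\begin{lemma}\label{lem:window}
Suppose that two toric factorizations have the same total monodromy. After Hurwitz moves and shifts that do not change their toric models, they are toric at the same vector.
\end{lemma}
\begin{proof}
Let $v_\bullet$ be toric at $u$. With $w$ and $i$ as in the definition of $\hat w$, apply $\tau_{v_n}^{-1}\cdots\tau_{v_{i+1}}^{-1}$ to
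\[(v_{i+1}[2],\ldots,v_n[2],v_1,\ldots,v_i).\]
The result is toric at $\hat w$ and has the same toric model. It is obtained from $v_\bullet$ by Hurwitz moves: bring the last $n-i$ factors to the front, then conjugate them by the inverse of their own product. Repeating this, we may advance $u$ to any larger graded vector in the same component of the set of phases decreased by $\gamma$.

If $\gamma$ fixes no phase, this set is $\bR$. Otherwise the matrix of $\gamma$ is parabolic or hyperbolic, and the set has one component in each half turn. In either case shifts permute the components transitively.
\end{proof}

\subsection{The Picard lattice}

Let $\calA$ be an anticanonical category with a full exceptional collection $E_\bullet$ whose graded classes $v_\bullet$ are toric at $u$. Choose
\[u=w_1<\cdots<w_k<w_{k+1}=\gamma^{-1}u\]
so that consecutive terms are frames and every $\hat v_i$ occurs. Under the developing map this sequence comes from a smooth complete fan. Let $(X,D)$ be the resulting generic pair, and let $D_j$ be the boundary component corresponding to $w_j$. Define
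\[\rL:=\Big\{(x,y)\in\rG\oplus\bZ^k: f(x)=\sum_j y_jw_j\Big\},\]
with the bilinear form
\[(x,y)\cdot(x',y'):=-\chi(x,x')+\sum_{j<l}y_jy'_l\langle w_j,w_l\rangle.\]
This form is symmetric, because $\chi(x,x')-\chi(x',x)=\langle f(x),f(x')\rangle$ by \eqref{eq:tri}. The lattice $\rL$ depends on $\calA$ and the $w_j$, but not on $E_\bullet$.

Let $\delta_j$ be the standard basis of $\bZ^k$. An exceptional object $Q$ of graded class $w_j$, with $j\leq k$, \emph{represents} the element $\{Q\}:=([Q],\delta_j)\in\rL$. If $Q'$ has graded class $w_l$, with $j\leq l\leq k$, then
\begin{equation}\label{eq:int}
\{Q\}\cdot\{Q'\}=-\chi(Q',Q).
\end{equation}

Let $P_i$ be the right mutation of $E_i$ through $E_{i+1},\ldots,E_n$. It has graded class $\hat v_i$. The classes $p_i=[P_i]$ and $e_i=[E_i]$ satisfy $\chi(p_i,e_l)=\delta_{il}$, and $\chi(p_i,p_l)=0$ for $i<l$.

\begin{proposition}\label{prop:pic}
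There is an isometry $\rL\cong\Pic(X)$ which takes $\{P_i\}$ to $Z_i$ and identifies the coordinate $y_j$ with intersection against $D_j$.
\end{proposition}
\begin{proof}
On a toric surface, the two neighbours of a ray add up to that ray multiplied by minus the self-intersection of its divisor. If $(w,w')$ is a frame then $\tau_w^{-1}w'=w'+w$, so each blown-up point raises the coefficient in the developed relation by one. Thus
\[w_{j-1}+D_j^2\,w_j+w_{j+1}=0\qquad(1<j<k).\]
These relations are a basis of the relations among $w_1,\ldots,w_k$, and the $p_i$ are a basis of $\rG$. So $\rL$ has a basis consisting of the $\{P_i\}$ and the elements
\[d_j=(0,\delta_{j-1}+D_j^2\,\delta_j+\delta_{j+1})\qquad(1<j<k).\]
Map it to the basis of $\Pic(X)$ formed by the $Z_i$ and $D_2,\ldots,D_{k-1}$. On basis elements, $y_j$ agrees with intersection against $D_j$ for all $1\leq j\leq k$. The definition of the form gives $d_j\cdot(x,y)=y_j$, and \eqref{eq:int} gives $\{P_i\}\cdot\{P_l\}=-\delta_{il}$. So the Gram matrices agree.
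\end{proof}

A class on $X$ is determined by its intersections with the $Z_i$ and $D_j$. It follows that the isometry is compatible with corner blow-ups, which refine the sequence $w_j$.

We next vary the toric model. Suppose that the fan contains $-v_i$. Projection along $v_i$ is then a ruling of the toric surface. Let $Z_i^*$ be the strict transform of the fibre through the $i$th blown-up point. As $X$ is generic, $Z_i^*$ is an interior exceptional curve, with $Z_i^*\cdot Z_i=1$ and $Z_i^*\cdot Z_l=0$ for $l\neq i$. Contracting $Z_i^*$ in place of $Z_i$ gives a new toric model, called an \emph{elementary transformation}.

\begin{theorem}\label{thm:hk}\textup{\cite[Proposition 3.27]{HK}}
Any two toric models of a Looijenga pair are related by corner blow-ups and elementary transformations.
\end{theorem}

\begin{proposition}\label{prop:models}
Every toric model of $(X,D)$ is given by a collection obtained from $E_\bullet$ by mutations and shifts. The class of every interior exceptional curve on $X$ is represented by an exceptional object.
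\end{proposition}
\begin{proof}
We show that an elementary transformation is realized by mutations and shifts that keep the collection toric at $u$ and preserve the isometry of Proposition \ref{prop:pic}. Both claims then follow from Theorem \ref{thm:hk}, since every interior exceptional curve is one of the $Z_i$ in some toric model.

Suppose that $v_i\geq u[1]$; the other case is the inverse operation. The transformation lowers the self-intersection of the toric divisor of $v_i$ by one and raises that of $-v_i$ by one. So it changes the fan by applying $\tau_{v_i}$ to the rays between $v_i[-1]$ and $v_i$. Let $r$ be the last index with $v_r>v_i[-1]$. The new factorization is
\[(v_1,\ldots,v_{i-1},\tau_{v_i}v_{i+1},\ldots,\tau_{v_i}v_r,v_i[-1],v_{r+1},\ldots,v_n).\]
It is toric at $u$, and is realized by left mutation of $E_{i+1},\ldots,E_r$ through $E_i$, followed by a shift of $E_i$. Substituting in the definition of the developing map shows that each boundary component keeps its vector $w_j$.

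The new dual basis consists of the $p_l$ with $l\neq i$, together with
\[p_i^*=-p_i-\sum_{l=i+1}^r\chi(e_i,e_l)\,p_l.\]
The corresponding object $P_i^*$ has as graded class the developed image of $v_i[-1]$. So \eqref{eq:int} gives $\{P_i^*\}\cdot\{P_i\}=-\chi(p_i,p_i^*)=1$. Proposition \ref{prop:pic}, applied to the new collection, gives $\{P_i^*\}\cdot\{P_l\}=0$ for $l\neq i$. Thus the old isometry takes $\{P_i^*\}$ to a class with the same intersection numbers as $Z_i^*$ against all $Z_l$ and $D_j$. That class is $Z_i^*$, so the two isometries agree.
\end{proof}

\begin{corollary}\label{cor:welldefined}
Toric models of equivalent Looijenga pairs give equivalent factorizations.
\end{corollary}
\begin{proof}
Exceptional curves are stable under deformation, so a toric model extends, with the same factorization, to the nearby fibres of any family of pairs. It therefore suffices to compare two models of a single pair. By moving the points blown up in the first model, we may assume that the pair is generic. Now apply Proposition \ref{prop:models} to any category $\calA(V_\bullet)$ realizing the first factorization.
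\end{proof}

\subsection{A vanishing theorem}

In this subsection $\calA$ is an anticanonical category with a full exceptional collection.

\begin{proposition}\label{prop:vanish}
Suppose that the period of $\calA$ is injective and that $\gamma u<u$. Then $F$ kills no nonzero object, and
\[\Hom(A,B)=0\quad\text{whenever}\quad FA\in\bD^{\geq u}\text{ and }FB\in\bD^{<u}.\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop:normal}, there is a full exceptional collection $E_\bullet$ that is toric at $u[-1]$. The $FE_i$ are pairwise non-isomorphic, because the period is injective, and their phases are non-increasing. So $\Hom(E_i,E_l[j])=0$ for $i\neq l$ and $j\leq0$. The extension closure of the $E_i$ is therefore the heart of a bounded t-structure \cite[Lemma 3.14]{Mac}, and
\[F(\calA^{\leq0})\subset\bD^{\geq u[-1]},\qquad F(\calA^{\geq0})\subset\bD^{<u[1]}.\]
We write $I_{\leq-1}\to I\to I_{\geq0}$ for the truncation triangle of an object $I$.

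Suppose that $FI=0$. Then $FI_{\geq0}\cong FI_{\leq-1}[1]$ lies in $\bD^{<u[1]}\cap\bD^{\geq u[1]}=0$. The same applies to all shifts of $I$, so $F$ kills every cohomology object of $I$. Their classes lie in the kernel of the period and so vanish. As nonzero objects of the heart have nonzero classes, $I=0$.

Now let $A\to B$ be a morphism, with cone $K$. It factors through the fibre $I$ of $B\to K_{\geq0}$, and the octahedral axiom gives triangles
\[A\to I\to K_{\leq-1},\qquad K_{\geq0}[-1]\to I\to B.\]
The first shows that $FI\in\bD^{\geq u}$ and the second that $FI\in\bD^{<u}$. Hence $FI=0$, so $I=0$ and the morphism vanishes.
\end{proof}

The numerical consequence of this result needs no assumption on the period.

\begin{proposition}\label{prop:positive}
Let $Q,Q'\in\calA$ be exceptional objects with graded classes $w\leq w'<\gamma^{-1}w$. Then either $\chi(Q',Q)\leq0$, or $w=w'$ and $[Q]=[Q']$.
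\end{proposition}
\begin{proof}
Write $\calA=\calA(V_\bullet)$ and let the $V_i$ vary in their fine moduli spaces. This gives a smooth proper family of categories. Its stack of objects is locally geometric and locally of finite presentation over the base, with relative tangent complex $\RHom(Q,Q)[1]$ at $Q$ \cite{TV}. So it is smooth over the base at $Q$ and $Q'$, and both objects extend over an \'etale neighbourhood. After shrinking this neighbourhood they remain exceptional, with the same classes in $\rG$ and the same graded classes. By Lemma \ref{lem:period}, we may therefore assume that the period is injective.

We have $\gamma w\leq\gamma w'<w\leq w'$, so Proposition \ref{prop:vanish} applies with $u=w$ and with $u=w'$. Taking $u=w$ gives
\[\Hom(Q',Q[j])=\Hom(Q,\omega Q'[2-j])^\vee=0\qquad\text{for }j\geq2.\]
Taking $u=w'$ gives $\Hom(Q',Q[j])=0$ for $j<0$, and also for $j=0$ if $w<w'$.

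So $\chi(Q',Q)\leq0$ unless $w=w'$ and there is a nonzero map $Q'\to Q$. In that case $\Hom(Q',\omega Q)=0$, so the map stays nonzero after applying $F$. A nonzero map between stable objects of the same graded class is invertible. Hence $F$ kills its cone, and $Q'\cong Q$.
\end{proof}

By \eqref{eq:int}, this says that \emph{distinct elements of $\rL$ represented by exceptional objects intersect non-negatively.}

\subsection{Classification}

We can now recover the Looijenga pair from the category.

\begin{theorem}\label{thm:torelli}
If two full exceptional collections in the same anticanonical category have toric factorizations, then the associated Looijenga pairs are equivalent.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:basic} and Lemma \ref{lem:window}, we may assume that both collections are toric at $u$. Choose one sequence $w_j$ containing the developed vectors of both, and let $(X,D)$ and $(X',D')$ be the resulting generic pairs. Proposition \ref{prop:pic} gives isometries
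\[\Pic(X')\cong\rL\cong\Pic(X),\]
whose composite takes $D_j'$ to $D_j$. Let $\alpha\in\Pic(X)$ be the image of one of the exceptional curves $Z_i'$ of the second toric model. Then $\alpha^2=\alpha\cdot K_X=-1$ and $\alpha\cdot D_j\geq0$ for all $j$.

We claim that $\alpha$ is the class of an interior exceptional curve. Suppose not. By Propositions \ref{prop:models} and \ref{prop:positive}, we then have $\alpha\cdot Z\geq0$ for every interior exceptional curve $Z$ on $X$. Let $H$ be the pull-back of an ample effective toric divisor from the toric model of $X$. It is nef, it has $K_X\cdot H<0$, and it is a non-negative combination of the $D_j$ and $Z_l$. So $(K_X-\alpha)\cdot H<0$, and $K_X-\alpha$ is not effective. By Riemann-Roch, $\alpha$ is effective.

Since $\alpha^2<0$, there is an irreducible curve $Z$ with $\alpha\cdot Z<0$, and then $Z^2<0$. This curve is not a component of $D$. By adjunction and genericity it is an interior exceptional curve, which is a contradiction.

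The images of $Z_1',\ldots,Z_n'$ are thus the classes of disjoint interior exceptional curves on $X$. Contracting them gives a pair with the same self-intersection sequence as the toric model of $X'$, and hence gives that toric pair. So $X$ and $X'$ are blow-ups of one toric pair, with the same number of points on each boundary component. Moving the points deforms one into the other.
\end{proof}

The two classification theorems follow. For $n\geq12$, let $Y_n$ be the quasi Landau-Ginzburg model with $n$ singular fibres and factorization $(b,3a+b,6a+b,a,\ldots,a)$.

\begin{theorem}\label{thm:lf}
The following is a complete list, without repetitions, of the genus one Lefschetz fibrations over a disc with rotation number at most one:
\begin{itemize}
\item one fibration for each equivalence class of non-toric Looijenga pairs, given by the factorization of any toric model;
\item the fibrations $Y_n$ for $n\geq12$.
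\end{itemize}
\end{theorem}
\begin{proof}
In case (2) of Lemma \ref{lem:rho}, the total monodromy is conjugate to the positive braid $\tau_a^{n-12}J^4$. This is the total monodromy of $Y_n$, as one sees by comparing matrices and degrees. So the fibration is $Y_n$, by Theorem \ref{thm:orevkov}.

By Corollary \ref{cor:welldefined}, each class of pairs determines a fibration, which falls under case (1). Every fibration in case (1) arises in this way, by Proposition \ref{prop:normal}. Finally, suppose that two toric factorizations are equivalent. After applying an element of $\Gamma$ to one of them, they are related by Hurwitz moves. By Example \ref{ex:directed} and Proposition \ref{prop:basic}, they then come from two collections in the same category. So their pairs are equivalent, by Theorem \ref{thm:torelli}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\calA$ be an anticanonical category with a silting object and Serre dimension at most two. Then $\calA$ has a full exceptional collection, and the Lefschetz fibration $Y(\calA)$ given by its factorization does not depend on the collection.

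The fibrations that occur are exactly those of Theorem \ref{thm:lf}. If $v_\bullet$ is a factorization of such a fibration $Y$, then the categories with $Y(\calA)\cong Y$ are, up to isomorphism, the members of the irreducible family $\calA(V_\bullet)$, where $C$ is any elliptic curve and $V_i$ is any stable sheaf of class $\pm v_i$.
\end{theorem}
\begin{proof}
Proposition \ref{prop:silting} provides a collection, and $\rho\leq1$ by Lemma \ref{lem:dim}. The total monodromy depends only on $\calA$, and in case (2) of Lemma \ref{lem:rho} it determines the fibration. In case (1), any two collections may be mutated into toric ones. These have equivalent factorizations, by Theorem \ref{thm:torelli} and Corollary \ref{cor:welldefined}. The remaining statements follow from Example \ref{ex:directed}, Proposition \ref{prop:basic} and Lemma \ref{lem:dim}.
\end{proof}

\begin{remark}
The fibration attached to $(X,D)$ is the almost toric fibration on the complement of a neighbourhood of $D$ \cite{Sym}. The usual trichotomy for Looijenga pairs (see \cite{Man}) reads as follows. If $D$ is not negative semidefinite, then $\rho<1$. If $D$ is strictly negative semidefinite, we obtain the quasi Landau-Ginzburg models with $n<12$. If $D$ is negative definite, then $\rho=1$ and the monodromy is hyperbolic; these are the pairs that govern smoothings of cusp singularities \cite{GHK,Eng}.
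\end{remark}

\section{Noncommutative Quasi del Pezzo Surfaces}\label{sec:ncdp}

We now locate the families that contain commutative surfaces. The definition of a quasi Landau-Ginzburg model \cite[Definition 4.6]{HT} includes a primitivity condition, which says that the integers $\langle v_i,a\rangle$ have no common factor. We first observe that it is automatic.

\begin{lemma}\label{lem:qlg}
A factorization with $\gamma=\tau_a^{n-12}$ is related by Hurwitz moves and a power of $\tau_a$ to
\[(b,3a+b,6a+b,a,\ldots,a)\quad\text{or}\quad(b,2a+b,2a+b,4a+b).\]
\end{lemma}
\begin{proof}
If $n\leq2$, the trace condition forces the $v_i$ to be parallel, which contradicts $\rho=1$. So $n\geq3$. Suppose that $g\geq1$ divides every $\langle v_i,a\rangle$, and let $h$ be the linear map with $ha=a$ and $hb=b/g$. The vectors $hv_i$ are integral and primitive. Conjugation by a lift of $h$ fixes $[2]$, and takes $\tau_{v_i}$ to $\tau_{hv_i}^g$ and $\tau_a$ to $\tau_a^g$. Taking degrees gives $gn=g(n-12)+12$, so $g=1$. Thus the factorization defines a quasi Landau-Ginzburg model, and \cite[Theorem 4.15]{HT} applies.
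\end{proof}

\begin{definition}
A \emph{noncommutative quasi del Pezzo surface} is an anticanonical category isomorphic to
\[\calA(L_0,L_3,L_6,\calO_{q_1},\ldots,\calO_{q_{n-3}})\quad\text{or}\quad\calA(L_0,L_2,L_2',L_4),\]
where the $q_i$ are points of $C$ and $L_d$, $L_d'$ are line bundles of degree $d$.
\end{definition}

These are the descriptions of the derived categories of noncommutative planes and quadrics, and of the blow-ups of the planes, that one obtains by restricting the standard exceptional collections to the anticanonical curve; see \cite{BP}, \cite{VdB} and \cite[Theorem 11.31]{Rai}.

\begin{theorem}\label{thm:ncdp}
Let $\calA$ be an anticanonical category with a silting object, and let $G$ be a classical generator. Then $\calA$ is a noncommutative quasi del Pezzo surface if and only if the cohomology of $\RHom(G,\omega^mG)$, for $m\geq0$, lies in a bounded range of degrees and has dimension growing subexponentially in $m$.
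\end{theorem}
\begin{proof}
The condition does not depend on $G$, so we may take the sum of a full exceptional collection. By \eqref{eq:growth}, it is then equivalent to the same condition on the complexes $H_m$. Their degrees are bounded if and only if $\rho=1$. In that case $\gamma$ fixes a phase, so it is either hyperbolic or conjugate to $\tau_a^{n-12}$. In the first case $|\langle v_1,\gamma^mv_1\rangle|$ grows exponentially, and in the second $H_m$ has dimension $O(m)$. The result follows from Lemma \ref{lem:qlg} and Proposition \ref{prop:basic}.
\end{proof}

\section{Mirror Symmetry}\label{sec:mirror}

Let $\pi\colon Y\to\Delta$ be a genus one Lefschetz fibration, with fibre $\check C$ over a point of $\partial\Delta$. A \emph{complexified symplectic form} is a closed $2$-form $\Omega=B+i\eta$, where $\eta$ is symplectic, positive on the fibres, and K\"ahler near the critical points. A choice of vanishing paths gives Lagrangian thimbles $t_i$. Following \cite{AKO}, equip the vanishing cycle $\partial t_i$ with a grading, the spin structure that extends over $t_i$, and a flat line bundle with holonomy $\exp(-2\pi i\int_{t_i}B)$. The \emph{Fukaya-Seidel category} $\Fuk(Y,\Omega)$ is generated by the directed subcategory on these branes.

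Put $\lambda=\int_{\check C}\Omega$ and $C=\bC/(\bZ+\lambda\bZ)$. Mirror symmetry for elliptic curves \cite{PZ,Pol,AS} gives an equivalence $\Fuk(\check C,\Omega)\simeq\bD(C)$, which takes the vanishing cycles to stable objects $V_i$ with the same classes. So $\Fuk(Y,\Omega)$ is the anticanonical category $\calA(V_\bullet)$. Its Grothendieck group is $\mathrm{H}_2(Y,\check C;\bZ)$, and there is an exact sequence
\begin{equation}\label{eq:h2}
0\longrightarrow\bZ[\check C]\longrightarrow\mathrm{H}_2(Y,\bZ)\longrightarrow\ker f\longrightarrow0.
\end{equation}

\begin{proposition}\label{prop:mirrormap}
The period of $\Fuk(Y,\Omega)$ is the homomorphism $\ker f\to\bC/(\bZ+\lambda\bZ)\cong\Pic^0(C)$ given by integrating $\Omega$. For each $\lambda$ in the upper half plane, every homomorphism occurs.
\end{proposition}
\begin{proof}
Consider formal sums $\sum k_iN_i$ of branes on essential simple curves that bound a chain $S$ in $\check C$. Such a sum has a determinant in $\Pic^0(C)$ and a flux
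\[\int_S\Omega+\frac{1}{2\pi i}\sum k_i\log\operatorname{hol}(N_i)\in\bC/(\bZ+\lambda\bZ).\]
By the explicit formulas of \cite{PZ}, the two agree on differences of isotopic branes, up to an overall sign that we absorb into the identification of $\Pic^0(C)$. Both vanish on $N+N[1]$. Both vanish on $N+N'-N\#N'$, where $N$ and $N'$ meet once and $N\#N'$ is their surgery of zero flux, since this surgery is a mapping cone. By the Euclidean algorithm, these sums generate all null-homologous ones. So determinant and flux agree.

As the thimbles are Lagrangian, the flux of $\sum k_i\partial t_i$ is the integral of $\Omega$ over the cycle $S-\sum k_it_i$. This proves the first claim.

By the Gompf-Thurston construction \cite[Section 10.2]{GS}, every class in $\mathrm{H}^2(Y,\bR)$ that is positive on $\check C$ contains a form $\eta$ as above; here we use that the area form of the disc is exact. The class of $B$ is arbitrary, so the second claim follows from \eqref{eq:h2}.
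\end{proof}

By Lemma \ref{lem:period}, the number $\lambda$ and the periods of $\Omega$ modulo $\bZ+\lambda\bZ$ are exactly the parameters of the sequences $V_\bullet$, up to translation and tensoring by degree zero line bundles. This is the correspondence between moduli and symplectic structures asked for in \cite[Section 5]{HT}. In the last statement, $r\colon\rE\to\rG$ is the right adjoint of $f$.

\begin{theorem}\label{thm:mirror}
\begin{enumerate}
\item Every anticanonical category with a silting object is isomorphic to some $\Fuk(Y,\Omega)$. If its Serre dimension is at most two, then $Y$ is unique.
\item Let $X$ be a rational surface with a smooth anticanonical curve $C$. There is a quasi Landau-Ginzburg model $Y$ with $12-K_X^2$ singular fibres, a form $\Omega$, and equivalences
\[\bD(X)\simeq\Fuk(Y,\Omega),\qquad\bD(C)\simeq\Fuk(\check C,\Omega)\]
commuting with the restriction functors.
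\item For a quasi Landau-Ginzburg model $Y$, a form $\Omega$ arises as in \textup{(2)} if and only if its period on $r(a)$ vanishes in $\bC/(\bZ+\lambda\bZ)$, for some primitive vector $a$ fixed by the total monodromy.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), write the category as $\calA(V_\bullet)$ and let $Y$ have factorization $v_\bullet$. By Proposition \ref{prop:mirrormap}, we may choose $\Omega$ to give the same curve and the same period. Lemma \ref{lem:period} then provides the isomorphism. Uniqueness is part of Theorem \ref{thm:main}.

For (2), $\bD(X)$ is anticanonical by Example \ref{ex:surface} and has a full exceptional collection \cite{Orl}. Since $\omega$ is tensor product with $\calO(K_X)$, we have $\gamma=\tau_a^{-K_X^2}$, and so $n=12-K_X^2$. Now apply (1) and Lemma \ref{lem:qlg}.

In (3), the condition is necessary because $r(a)$ is the class of a point of $X$, whose derived restriction to $C$ has trivial determinant. Conversely, use Lemma \ref{lem:qlg} to write $\Fuk(Y,\Omega)$ as a noncommutative quasi del Pezzo surface with $L_0=\calO_C$.

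In the first case $r(a)=e_1-2e_2+e_3$, so the condition says that $L_6\cong L_3^2$. Embed $C$ in $\bP^2$ by $L_3$, and blow up the $q_i$ in turn on the strict transforms of $C$. The pull-backs of $\calO$, $\calO(1)$, $\calO(2)$ and of the structure sheaves of the exceptional curves form a full exceptional collection \cite{Orl}, which restricts to the given sequence.

In the second case $r(a)=e_1-e_2-e_3+e_4$, so $L_4\cong L_2\otimes L_2'$. If $L_2\not\cong L_2'$, these bundles embed $C$ in $\bP^1\times\bP^1$, and we take $(\calO,\calO(1,0),\calO(0,1),\calO(1,1))$. Otherwise the double cover given by $L_2$ embeds $C$ in $\mathbb{F}_2$, disjointly from the negative section $s$. We then take $(\calO,\calO(h),\calO(s+h),\calO(s+2h))$, where $h$ is a fibre. In each case Proposition \ref{prop:basic}(1) completes the proof.
\end{proof}

We end by noting the limits of these results. Theorem \ref{thm:mirror}(1) produces a fibration in every Serre dimension, but we have not shown that it is unique when $\rho>1$. The proof of Proposition \ref{prop:vanish} needs a heart whose phases fit into one full turn, and our construction gives none in that range. We also do not know whether every anticanonical category of Serre dimension at most two has a silting object, once any Calabi-Yau summand has been removed.

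\end{document}
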